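\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title{The Probability that a Random Graph has Deficient Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic probability that the rank of $G(n,p)$ is smaller than its number of non-isolated vertices, for all $p\ge \ln n/(2n)$ bounded away from $1/2$ and $1$. It is $1+o(1)$ times the probability that two vertices have the same nonempty neighborhood. In particular, $G(n,p)$ is singular with probability $(1+o(1))n(1-p)^{n-1}$ for $(1+\ep)\ln n/n\le p\le 1/2-\ep$. At $p=1/2$ the singularity probability is $2^{-n+o(n)}$.
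\end{abstract}
\maketitle

\section{Introduction}

Write $A$ for the adjacency matrix of a graph $G$ on $[n]$, and $i(G)$ for its number of isolated vertices. Call two vertices \emph{twins} if they have the same nonempty neighborhood. Isolated vertices give zero columns of $A$, and twins give equal columns.

\begin{fact}
$\rank A\le n-i(G)$, and the inequality is strict if $G$ has twins.
\end{fact}

Costello and Vu \cite{CV} proved that equality holds for $G=G(n,p)$ with probability $1-O((\ln\ln n)^{-1/4})$ when $c\ln n/n\le p\le1/2$ and $c>1/2$. They also asked for the true size of the singularity probability. We show that, away from $p=1/2$, twins account for almost all of the failure probability. Put $q=1-p$. The expected number of pairs of twins is
\[
T=\binom n2\,q\,\Big((p^2+q^2)^{n-2}-q^{2(n-2)}\Big).
\]

\begin{theorem}\label{main}
Fix $\ep>0$ and let $G=G(n,p)$ with $\ln n/(2n)\le p\le1-\ep$.
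\begin{enumerate}
\item[(i)] If $|p-1/2|\ge\ep$, then
\[
\P\big(\rank A<n-i(G)\big)=(1+o(1))\,\P(G\text{ has twins}).
\]
If also $p\ge c\ln n/n$ for a constant $c>1/2$, both sides are $(1+o(1))T$.
\item[(ii)] If $p=1/2+o(1)$, then $\P(\rank A<n-i(G))=2^{-n+o(n)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $p=c\ln n/n$ with $c>1/2$, the failure probability is therefore $(c^2/2+o(1))\,n^{1-2c}\ln^2n$. Part (i) also covers the window around $\ln n/(2n)$ in which twins disappear. Part (ii) is less precise: it gives only the exponential rate, and we have not been able to do better there.
\end{remark}

\begin{corollary}\label{cor}
For fixed $\ep>0$, the probability that $G(n,p)$ is singular is
\[
\begin{cases}
(1+o(1))\,nq^{n-1}&\text{if }(1+\ep)\ln n/n\le p\le1/2-\ep,\\
2^{-n+o(n)}&\text{if }p=1/2,\\
(1+o(1))\binom n2q(p^2+q^2)^{n-2}&\text{if }1/2+\ep\le p\le1-\ep.
\end{cases}
\]
\end{corollary}

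The typical rank is known well below the range of \cite{CV}; see \cite{CV2,DGM,GKSS}, and see \cite{AE,BR} for the behavior at the threshold. Less was known about the exceptional probability. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} proved an exponential singularity bound for symmetric sign matrices. Liang, Yu and Yu \cite{LYY} obtained the bound $2e^{-c_pn}$ for $G(n,p)$ with $p$ fixed. Two preprints of OpenAI \cite{OA1,OA2} determine the exponential rate for symmetric sign matrices with a fixed bias, up to a factor $e^{o(n)}$. For $p=o(1)$ we know of no earlier bound $e^{-\Omega(np)}$ valid throughout the sparse range, and we know of no earlier asymptotic formula for fixed $p$. For matrices without symmetry, such formulas are due to Litvak and Tikhomirov \cite{LT}, Huang \cite{Hua}, Jain, Sah and Sawhney \cite{JSS}, and Hu, Song and Wu \cite{HSW}.

Section 2 states four lemmas and describes where the ideas in their proofs come from. Section 3 deduces the results above, Sections 4--9 prove the lemmas, and Section 10 discusses what remains open.

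{\bf Notation.} Throughout, $n$ is large and $d=np$. The letters $c,C$ denote positive constants that may change from line to line. The corank of a matrix is the dimension of its right kernel. A Bernoulli vector has independent entries equal to $1$ with probability $p$ and to $0$ otherwise.

\section{Outline and main lemmas}

\begin{definition}
Let $\F$ be a field and $y\in\F^n$. A \emph{$y$-circuit} is a minimal set among the supports of nonzero solutions of $Aw=y$. A $0$-circuit is called a \emph{circuit}.
\end{definition}

The columns of a $y$-circuit $S$ have rank at least $|S|-1$. The solution supported on $S$ is unique, up to scaling when $y=0$. Over any field, circuits of size one are isolated vertices and circuits of size two are twins. So the task is to show that longer circuits are much rarer than twins. For small $p$ we do this modulo a large prime.

\begin{lemma}\label{sshort}
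There are absolute constants $c,C>0$ with the following property. Let $C/n\le p\le c$, let $N\ge C$ be prime, and let $y\in\F_N^n$ have at most $5d$ nonzero entries. For $s_0\ge1$, the probability that there is a $y$-circuit of size between $s_0$ and $0.9n$ is at most $2ne^{-0.8s_0d}+e^{-cn}$.
\end{lemma}

\begin{lemma}\label{slong}
There is an absolute constant $p_0>0$ with the following property. Let $\ln n/(2n)\le p\le p_0$, and let $N\in[e^{100d},2e^{100d}]$ be prime. The probability that $A$ has a kernel vector over $\F_N$ with more than $0.9n$ nonzero entries is at most $e^{-3d}$.
\end{lemma}

To prove Lemma \ref{slong} we count structured solutions of $Aw=y$ on the Fourier side. Applying Cauchy--Schwarz to three off-diagonal blocks turns this count into a moment of the kernel of a matrix with independent entries. The Fourier transforms are taken \emph{after} discarding atypical blocks. This is what allows us to go below the probability $e^{-d}$ of a zero row. The moment is estimated by the row replacement method of Kahn, Koml\'os and Szemer\'edi \cite{KKS}, with level sets as in Hal\'asz \cite{Hal} and a gain growing with the corank as in \cite{HKSS}. Other comparisons with off-diagonal blocks appear in \cite{CJMS,LYY}.

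For larger $p$ we work with all primes at once. In the next two lemmas $\ep>0$ is fixed and $\ep\le p\le1-\ep$.

\begin{lemma}\label{dshort}
For every $\eta>0$ there is $\gamma>0$ such that the probability that $A$ has a circuit of size between $3$ and $\gamma n$, over $\Q$ or over some $\F_\ell$, is at most $\big((1+|1-2p|^3)/2+\eta\big)^n$.
\end{lemma}

\begin{lemma}\label{dlong}
Fix $\gamma,\eta>0$. The probability that $\rank A<n-i(G)$, while $A$ has no circuit of size between $2$ and $\gamma n$ over $\Q$ or any $\F_\ell$, is at most $(p^pq^q+\eta)^n$.
\end{lemma}

The setting for Lemma \ref{dlong} is that of \cite{OA1,OA2}: the pairing on $\Z^n/B\Z^n$ for a principal minor $B$, the reverse Minkowski theorem, and a small cover of the subspaces of low height. Lemma \ref{cover} below is a weak form of \cite[Theorem 4.1]{OA1}. Lemma \ref{lattice}(a) is proved in \cite{OA2} for a model with fixed $p$ and random diagonal. We give different proofs of both and add an archimedean statement, Lemma \ref{lattice}(b). With it, a single well-chosen vertex deletion replaces the paths of minors used in those papers. The gap between $p^pq^q$ and $p^2+q^2$ is exploited as in \cite{JSS}.

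\section{Proof of the main result from the lemmas}

Let $X$ count pairs of twins, so that $\E X=T$. Put $\sigma=(p^2+q^2)^{n-4}$ and $\tau=\sigma-q^{2(n-4)}$. Then $\tau\ge p^2\sigma$ and $T=\Omega(n^2\tau)$. Between two disjoint pairs of twins, the four edges are all absent or all present. So two given disjoint pairs are both twins with probability at most $\tau^2+p^4\sigma^2\le2\tau^2$. Given a pair of twins, a third vertex shares their neighborhood with probability at most $p\max(p,q)^{n-4}=o(1/n)$. Hence $\E X(X-1)=O(T^2)+o(T)$, and
\begin{equation}\label{twins}
\frac{T}{1+o(1)+O(T)}\le\P(X>0)\le T.
\end{equation}
Also $T\le n^3p^2(p^2+q^2)^{n-3}$, which tends to zero when $p\ge c\ln n/n$ with $c>1/2$. It thus suffices for (i) to show that the event
\[
\mathcal D=\{\rank A<n-i(G),\ X=0\}
\]
has probability $o(\min(1,T))$.

Suppose first that $p\le p_0$, decreasing $p_0$ if necessary. On $\mathcal D$ the nonzero columns are dependent modulo $N$, so there is a circuit of size at least $3$ over $\F_N$. Lemmas \ref{sshort} and \ref{slong} give
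\[
\P(\mathcal D)\le2ne^{-2.4d}+2e^{-3d}.
\]
This is $o(1)$ because $d\ge\frac12\ln n$. It is $o(T)$ because $T\ge\binom n2(n-2)p^2q^{2n-5}\ge cnd^2e^{-2.1d}$.

If $p_0<p\le1-\ep$, then $T=(p^2+q^2+o(1))^n$. Lemmas \ref{dshort} and \ref{dlong} give
\[
\P(\mathcal D)\le\Big(\max\Big\{\tfrac12\big(1+|1-2p|^3\big),\ p^pq^q\Big\}+o(1)\Big)^n.
\]
For $p\ne1/2$, both terms in the maximum are less than $p^2+q^2=\frac12(1+|1-2p|^2)$, the second by the weighted AM--GM inequality. At $p=1/2$ all three equal $1/2$. This proves (i) and (ii).

For Corollary \ref{cor}, note that $A$ is singular exactly when $i(G)>0$ or $\rank A<n-i(G)$. In the stated ranges, Bonferroni's inequality gives $\P(i(G)>0)=(1+o(1))nq^{n-1}$. If $p\le1/2-\ep$, then $(p^2+q^2)/q\le e^{-2\ep p}$, so $T/(nq^{n-1})=O(d^2e^{-2\ep d})=o(1)$. If $p\ge1/2+\ep$, then $p^2+q^2-q=p(p-q)\ge\ep$, so $T$ dominates. \qed

\section{Proofs of Lemmas \ref{sshort} and \ref{dshort}}

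Let $X$ be a Bernoulli vector and let $w$ have $s$ nonzero entries. Over any field,
\begin{equation}\label{LO1}
\P(X\cdot w=a)\le\tfrac12\big(1+|1-2p|^s\big).
\end{equation}
Indeed, let each entry of $X$ be a fair coin with probability $2\min(p,q)$, and take its likelier value otherwise. A single fair coin in $\supp w$ makes the conditional probability at most $1/2$. Over $\F_N$ with $p\le1/2$, Fourier inversion and H\"older's inequality also give
\begin{equation}\label{LO2}
\P(X\cdot w=a)\le\frac1N\sum_{j\in\F_N}\big|q+pe^{2\pi ij/N}\big|^s\le\frac1N+\frac C{\sqrt{sp}}.
\end{equation}

If $R$ indexes a row basis of a symmetric matrix, the principal submatrix on $R$ is invertible. Together with the other entries in these rows, it determines the matrix. So over any fixed field,
\begin{equation}\label{corank}
\P(\text{some principal submatrix of $A$ has corank}\ge k)\le3^n\max(p,q)^{\binom k2}.
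\end{equation}

\begin{proof}[Proof of Lemma \ref{sshort}]
Let $J=\supp y$ and let $S$ be a $y$-circuit of size $s$.

Case 1: $s\le0.01/p$. No vertex outside $J$ has exactly one neighbor in $S$. Let $b$ count the vertices outside $S$ with a neighbor in $S$, let $a$ count the edges inside $S$, and let $j=|S\cap J|$. The columns in $S$ have at most $a+b+j$ nonzero rows, so $a+b+j\ge s-1$.

Put $t=\max(1,n/(sd^2))$. For a uniformly random $s$-set $S$, the probability of being a $y$-circuit is at most
\[
t^{1-s}\,\E\big[t^{a+b+j};\ \text{no vertex outside $S\cup J$ has exactly one neighbor in }S\big].
\]
Given $S$, this expectation factors. Each vertex outside $S\cup J$ contributes at most $1-spq^{s-1}+(t-1)s^2p^2$. Each vertex of $J\setminus S$ contributes at most $1+(t-1)sp$, and each pair in $S$ contributes $1+(t-1)p$. Finally, $\E t^j\le(1+(t-1)|J|/n)^s$. Since $t-1\le n/(sd^2)$, the expectation is at most $e^{-0.9sd+O(s)}$. Also $\binom nst^{1-s}\le n(ed^2)^s$. So this value of $s$ contributes at most $ne^{-0.8sd}$, and we sum over $s\ge s_0$.

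Case 2: $0.01/p<s\le0.9n$. We use a row exposure argument, as in \cite{FKS}. By \eqref{corank} we may assume that all principal submatrices have corank at most $n/20$. Then there is a set $I$ of at most $\min(s,n/20)$ vertices outside $S$ such that the rows $S\cup I$ of the columns $S$ span all the rows of these columns. Fix $S,I$ and expose those entries. They determine the solution $w$, up to scaling if $y=0$. The remaining $n-s-|I|$ equations are independent.

By \eqref{LO1}, each holds with probability at most $1-c_1$, where $c_1>0$ is absolute. Choose $\beta<1/4$ so small that there are at most $e^{c_1n/4}$ pairs $(S,I)$ with $s\le\beta n$. These pairs contribute at most $e^{-c_1n/4}$. For $s>\beta n$, \eqref{LO2} bounds the probability of each equation by $5^{-20}$. At least $n/20$ equations remain, so these pairs contribute at most $(4/5)^n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dshort}]
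Let $S$ be a circuit of size $s\in[3,\gamma n]$. If it is a circuit over $\F_\ell$ but not over $\Q$, its columns are independent over $\Q$. In that case $\ell$ divides a nonzero minor of these columns, on some set $I_1$ of $s$ rows. Let $I_2$ be a row basis of the columns $S$ over the field in question.

Fix $S,I_1,I_2$, and expose the rows $S\cup I_1\cup I_2$ of the columns $S$. There are now at most $n^2$ candidates for the field, and each determines the kernel vector up to scaling. By \eqref{LO1}, the other rows annihilate this vector with probability at most $((1+|1-2p|^3)/2)^{n-3s}$. There are $\exp(O(\gamma\ln(1/\gamma))n)$ triples $(S,I_1,I_2)$, so a small $\gamma$ suffices.
\end{proof}

\section{Some anti-concentration results modulo $N$}

In Sections 5--7, $p$ and $N$ are as in Lemma \ref{slong}, and $\F=\F_N$. All constants are absolute, and $p_0$ is chosen after all of them. Put
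\[
m=\lfloor(n-n/\ln N)/3\rfloor,\qquad D=mp,\qquad g=m/\ln N.
\]
Then $D\to\infty$, $\ln N\le400D$, $N^g=e^m$ and $g\ge1/(400p)$. Write $\omega(a)=e^{2\pi ia/N}$.

A vector in $\{0,1\}^m$ is \emph{regular} if it has between $D/2$ and $2D$ ones. A Bernoulli vector $X$ fails to be regular with probability at most $2e^{-D/8}$. For a subspace $U\subset\F^m$ define
\[
\rho(U)=\max_{a\in\F^m}\P(X\text{ is regular},\ X+a\in U^\perp).
\]

We compare $X$ with a sparser vector $Y_\tau$. This is a sum of $\tau$ independent copies of $e_i-e_j+\xi e_k$. Here $i,j,k,\xi$ are independent, $i,j,k$ are uniform in $[m]$, and $\xi$ equals $1,-1,0$ with probabilities $\frac18,\frac18,\frac34$. With
\[
\phi(u)=\frac1m\sum_i\omega(u_i),\qquad\psi(u)=|\phi(u)|^2\,\frac{3+\operatorname{Re}\phi(u)}4\in[0,1],
\]
we have
\[
\rho_\tau(U):=\P(Y_\tau\in U^\perp)=\frac1{|U|}\sum_{u\in U}\psi(u)^\tau.
\]

\begin{lemma}\label{odl}
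Let $V$ be an affine subspace of dimension at most $\kappa m$, where $\kappa\le1/4$ and $\tau,2D\le\kappa m$. Then $\P(Y_\tau\in V)\le(2\kappa)^\tau$ and $\P(X\text{ is regular},\ X\in V)\le(e\kappa)^{D/2}$.
\end{lemma}

\begin{proof}
Points of $V$ are determined by some set of at most $\kappa m$ coordinates. So a translate of $V$ contains at most $(2\kappa m)^\tau/\tau!$ sums of $\tau$ coordinate vectors. Each is the sum of the $\tau$ terms $e_i$ with probability at most $\tau!/m^\tau$. Conditioning on the other terms gives the first bound. For $j\le\kappa m$, the space $V$ contains at most $(e\kappa m/j)^j$ of the $\binom mj\ge(m/j)^j$ zero-one vectors with $j$ ones. This gives the second.
\end{proof}

\begin{lemma}\label{compare}
There is $c_0>0$ such that, with $\tau_0=\lfloor c_0D\rfloor$, every subspace $U$ satisfies $\rho(U)\le3\rho_{\tau_0}(U)+N^{-4}$.
\end{lemma}

\begin{proof}
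By Fourier inversion, it is enough to bound $\chi(u)=|\E[\omega(X\cdot u);X\text{ regular}]|$ by $3\psi(u)^{\tau_0}+N^{-4}$.

If $|\phi|\ge e^{-3}$, then $\psi\ge e^{-6}/2$ and $1-\psi\le3(1-\operatorname{Re}\phi)$. For small $c_0$ it follows that
\[
\chi\le e^{-qD(1-\operatorname{Re}\phi)}+2e^{-D/8}\le3\psi^{\tau_0}.
\]

Otherwise put $a=\max(|\phi|,\sqrt{2p})\le e^{-3}$, and condition on $X$ having $j\in[D/2,2D]$ ones. The mean of $\omega(X\cdot u)$ is then $\binom mj^{-1}$ times the coefficient of $z^j$ in $\prod_i(1+z\omega(u_i))$. On the circle $|z|=j/(ma)$ this product has modulus at most $\exp(m|z||\phi|+m|z|^2/2)\le e^{3j/2}$. By Cauchy's estimate, the modulus of the mean is at most
\[
(e^{3/2}a)^j\le a^{D/4}\le|\phi|^{D/4}+(2p)^{D/8}\le\psi^{D/12}+N^{-4}.\qedhere
\]
\end{proof}

Fix a constant $\gamma<1/4$ with $(e\gamma)^{D/2}\le N^{-6}$. Call $U$ \emph{$t$-spread} if it still has dimension at least $t$ after any set of at most $\gamma m$ coordinates is deleted.

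\begin{lemma}\label{gain}
For each constant $L\ge2$ there is $\delta>0$ such that, for all integers $t,\tau\ge1$, every $t$-spread $U$ satisfies
\[
\rho_\tau(U)\le(L^{-t}+e^{-\delta\tau})\,\rho_{\lfloor\delta\tau\rfloor}(U)+N^{-t/2}.
\]
\end{lemma}

\begin{proof}
Put $Q(u)=1-\psi(u)=2\E\sin^2(\pi Y_1\cdot u/N)$. The function $\sqrt Q$ is even and subadditive. Also $Q(u)\ge\frac2m\sum_i\|u_i/N\|^2$, where $\|\cdot\|$ is the distance to $\Z$. Let
\[
S_x=\{u\in U:Q(u)\le x\},\quad b=\lceil16L\rceil^3,\quad R=(2b+1)^2,\quad x_0=\gamma/(4R).
\]
We claim that
\begin{equation}\label{growth}
x\le x_0\ \text{ and }\ |S_x|\ge N^{-t/2}|U|\quad\Longrightarrow\quad|S_{Rx}|\ge L^t|S_x|.
\end{equation}

Choose $t$ coordinates in turn, each uniformly among those that are linearly independent of the earlier ones as functionals on $U$. There are always at least $\gamma m$ choices. Let $\Pi(u)\in\Z^t$ list these coordinates of $u$, represented in $(-N/2,N/2)$. For $u\in S_x$ we have $\E|\Pi(u)|^2\le N^2t/(8R)$. So we can fix the coordinates in such a way that $|\Pi(u)|^2\le N^2t/(4R)$ on a set $S'$ containing at least half of $S_x$.

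For $u$ uniform in $S'$, the entropy of $\Pi(u)$ is at least $\frac t2\ln N-\ln2$. This vector is determined by $\lceil\log_bN\rceil$ digits in base $b$. So for some $j\ge0$, the entropy of $\Pi(u)\bmod b^{j+1}$ given $\Pi(u)\bmod b^j$ is at least $\frac t3\ln b$. Partition $S'$ into classes according to $\Pi\bmod b^j$. In each class fix an element $u_*$, and one representative $r$ of each value of $\Pi\bmod b^{j+1}$ that occurs. By Jensen's inequality, there are at least $b^{t/3}|S'|$ pairs $(u,r)$ with $u$ and the representative $r$ in the same class. Map such a pair to
\[
\big(b(u-u_*)+r,\ \ b(\Pi(u)-\Pi(u_*))+\Pi(r)\big)\in S_{Rx}\times\Z^t.
\]
This map is injective: the second component modulo $b^{j+1}$ identifies $r$ and its class, and the first then identifies $u$. The second component has norm at most $N\sqrt t/2$, and the first determines it modulo $N$. At most $8^t$ integer vectors have norm at most $\sqrt t$. Hence $|S_{Rx}|\ge8^{-t}b^{t/3}|S'|$, which proves \eqref{growth}.

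Take $\delta=x_0/2$ and $\tau'=\lfloor\delta\tau\rfloor$. Outside $S_{x_0}$ we have $\psi^\tau\le e^{-\delta\tau}\psi^{\tau'}$. By \eqref{growth},
\[
\sum_{u\in S_{x_0}}\psi(u)^\tau\le\int_0^\infty|S_{\min(x,x_0)}|\,\tau e^{-\tau x}\,dx\le N^{-t/2}|U|+L^{-t}\sum_{u\in S_{Rx_0}}e^{-\tau Q(u)/R}.
\]
On $S_{Rx_0}$ we have $\psi\ge e^{-2Q}$, so $e^{-\tau Q/R}\le\psi^{\tau'}$. The lemma follows.
\end{proof}

\section{Kernels of matrices with independent entries}

Let $H$ be an $m\times m$ matrix with independent Bernoulli rows. Let $M=H+Z$, where $Z$ is any fixed matrix over $\F$. Call $H$ \emph{good} if the following two conditions hold.
\begin{enumerate}
\item At most $g$ rows and at most $g$ columns fail to be regular.
\item Every $r\times r$ submatrix with $r\ge\beta m$ has at least $pr^2/2$ ones.
\end{enumerate}
The constant $\beta>0$ is fixed in the proof of Lemma \ref{tail}. By Chernoff's inequality and a union bound, the first condition fails with probability at most $2e^{-Dg/9}$, and the second with probability at most $m4^me^{-\beta^2Dm/8}$. Since $Dg\ge m/400$, the matrix $H$ is good with probability at least $1-e^{-cn}$.

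\begin{lemma}\label{replace}
Let $g\le k\le m-r$, and let $\mathcal U$ be a family of subspaces with $\rho(U)\ge N^{-3}$, at most $W$ of which lie in any one subspace of dimension $r$. Suppose a random vector $Y$ satisfies $\P(Y\in U^\perp\setminus V)\ge\Lambda\rho(U)$ whenever $U\in\mathcal U$ and $\dim V<k$. Then
\[
\sum_{U\in\mathcal U}\P(H\text{ good},\ \corank M\le r,\ U\subset\ker M)\le e^{4m}\Lambda^{-k}W.
\]
\end{lemma}

\begin{proof}
Denote the summand by $P_U$. Take $k$ independent copies of $Y$, independent of $H$. With probability at least $(\Lambda\rho(U))^k$ they are linearly independent elements of $U^\perp$. If the event defining $P_U$ also holds, complete them by rows of $M$ to $m-r$ independent vectors. At least $k$ rows are unused, so there is a set $I$ of $k-\lfloor g\rfloor$ unused rows that are regular in $H$.

Let $M_I$ consist of the copies of $Y$ and the rows of $M$ outside $I$. It is independent of the rows in $I$, so
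\[
P_U\,(\Lambda\rho(U))^k\le\sum_I\rho(U)^{k-\lfloor g\rfloor}\,\P(\corank M_I\le r,\ U\subset\ker M_I).
\]
Now use $\rho(U)^{-g}\le e^{3m}$ and sum over $U$. There are at most $2^m$ sets $I$.
\end{proof}

\begin{lemma}\label{tail}
For every $r$, $\ \P(H\text{ good},\ \corank M=r)\le e^{10m}N^{-3r}$.
\end{lemma}

\begin{proof}
The bound is trivial for $r\le g$. Suppose $r\ge\beta m$, and choose an invertible submatrix of $M$ of order $m-r$. The complementary $r\times r$ block of $H$ is determined by the other entries, and it has at least $pr^2/2$ ones. So the probability is at most $4^mp^{\beta Dr/2}\le4^mN^{-3r}$.

Now let $g<r<\beta m$. Put $U=\ker M$ and $t=\lceil r/2\rceil$, so that $t\ge8$.

Case 1: $U$ is not $t$-spread. Then some set of at most $\gamma m$ columns has corank more than $r/2$. So at least $r/2-g$ columns that are regular in $H$ lie in the span of at most $\gamma m$ other columns of $M$. By Lemma \ref{odl}, this has probability at most $4^mN^{-6(r/2-g)}=4^me^{6m}N^{-3r}$.

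Case 2: $\rho(U)<N^{-3}$. A row basis determines $U$, and at least $r-g$ of the other rows are regular in $H$ and lie in $U^\perp$. This has probability at most $4^mN^{-3(r-g)}=4^me^{3m}N^{-3r}$.

Case 3: $U$ is $t$-spread and $\rho(U)\ge N^{-3}$. Take $\delta$ from Lemma \ref{gain} with $L=2$, and put $\tau_1=\lfloor\delta\tau_0\rfloor$. Lemmas \ref{compare} and \ref{gain} give
\[
\rho_{\tau_1}(U)\ge\tfrac1{12}\min(2^t,e^{\delta\tau_0})\,\rho(U).
\]
Choose a constant $\kappa\le1/4$ with $(2\kappa)^{\tau_1}\le N^{-4}$. By Lemma \ref{odl}, we can apply Lemma \ref{replace} to the family of all such $r$-dimensional $U$, with $Y=Y_{\tau_1}$, $k=\lceil\kappa m\rceil$, $W=1$ and $\Lambda=\frac1{13}\min(2^t,e^{\delta\tau_0})$. We have $2^{tk}\ge N^{3r}$ because $p$ is small. We fix $\beta$ so small that $e^{\delta\tau_0k}\ge N^{3\beta m}$. This case then contributes at most $e^{5m}N^{-3r}$.
\end{proof}

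Call $w\in\F^m$ \emph{structured} if it has more than $\gamma m$ nonzero entries and $\rho(\F w)\ge N^{-1/4}$. Let $\mathcal S$ be the set of structured vectors.

\begin{lemma}\label{moments}
We have
\begin{align*}
\E\big[N^{2\corank M};\ H\text{ good}\big]&\le2e^{10m},\\
\E\big[N^{\corank M}\,|\mathcal S\cap\ker M|;\ H\text{ good}\big]&\le e^{-30m}.
\end{align*}
\end{lemma}

\begin{proof}
Lemma \ref{tail} gives the first bound. It also shows that coranks above $45g$ contribute at most $2e^{-35m}$ to the second.

Take $L=e^{300}$ and the corresponding $\delta$. Put $\tau_1=\lfloor\delta\tau_0\rfloor$ and $\tau_2=\lfloor\delta\tau_1\rfloor$. The line $U$ spanned by a structured vector is $1$-spread, so Lemmas \ref{compare} and \ref{gain} give $\rho_{\tau_1}(U)\ge L\rho(U)/4$. We divide these lines into two families.

The first consists of those $U$ for which $\P(Y_{\tau_1}\in V)\le L\rho(U)/8$ for all subspaces $V\subset U^\perp$ with $\dim V<m/2$. Lemma \ref{replace} applies to it with $Y=Y_{\tau_1}$, $k=\lfloor m/2\rfloor$ and $\Lambda=L/8$.

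For any other line, take a $V$ violating this condition. Then $V^\perp$ is $\lfloor m/4\rfloor$-spread and $\rho_{\tau_1}(V^\perp)\ge\rho(U)$. By Lemma \ref{gain},
\[
\rho_{\tau_2}(U)\ge\rho_{\tau_2}(V^\perp)\ge e^{\delta\tau_1}\rho(U)/4.
\]
Choose a constant $\kappa\le1/4$ with $(2\kappa)^{\tau_2}\le N^{-1}$. By Lemma \ref{odl}, Lemma \ref{replace} applies to the second family with $Y=Y_{\tau_2}$, $k=\lceil\kappa m\rceil$ and $\Lambda=e^{\delta\tau_1}/5$.

For both families $\Lambda^{-k}\le e^{-140m}$, since $D\to\infty$. We take $r=\lfloor45g\rfloor$ and $W=e^{45m}$. Each line has $N\le e^m$ elements. So coranks at most $45g$ contribute at most $2e^{(45+1+4-140+45)m}=2e^{-45m}$.
\end{proof}

\section{Proof of Lemma \ref{slong}}

Partition $[n]$ into sets $V_0,V_1,V_2,V_3$, the last three of size $m$. Then $|V_0|\ge n/\ln N$ and $N^{|V_0|}\le e^{4m}$. Let $B$ be obtained from $A$ by deleting a fixed vertex of $V_0$. Write $w_a$ for the restriction of a vector $w$ to $V_a$.

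\begin{lemma}\label{structure}
For every $y\in\F^{n-1}$, the probability that $Bw=y$ for some $w$ with $w_1\in\mathcal S$ is at most $e^{-cn}$.
\end{lemma}

\begin{proof}
Condition on all entries outside the blocks $V_1\times V_2$, $V_2\times V_3$, $V_3\times V_1$ and their transposes. These three blocks are independent copies of $H$, and we may restrict to the event that all are good. For $\sigma=(w,\theta)$ and $\sigma'=(w',\theta')$ in $\F^m\times\F^m$, put
\[
f(\sigma,\sigma')=N^{-m}\,\big|\E\big[\omega(\theta^THw'+w^TH\theta');\ H\text{ good}\big]\big|.
\]
Apply Fourier inversion to the $3m$ equations indexed by $V_1\cup V_2\cup V_3$, and sum over $w$. With $\sigma_a=(w_a,\theta_a)$, the probability in question is at most
\[
e^{4m}\sum_{\sigma_1,\sigma_2,\sigma_3}f(\sigma_1,\sigma_2)f(\sigma_2,\sigma_3)f(\sigma_3,\sigma_1)\mathbf 1_{w_1\in\mathcal S}\ \le\ e^{4m}\,\|f\|_2^2\,\|f\mathbf 1_{w'\in\mathcal S}\|_2,
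\]
by Cauchy--Schwarz. If $H'$ is an independent copy of $H$, then
\[
\sum_{\theta,\theta'}f(\sigma,\sigma')^2=\P\big(H,H'\text{ good},\ (H-H')w'=0,\ (H-H')^Tw=0\big).
\]
Sum over $w,w'$ and apply Lemma \ref{moments} with $Z=-H'$. This gives $\|f\|_2^2\le2e^{10m}$ and $\|f\mathbf 1_{w'\in\mathcal S}\|_2^2\le e^{-30m}$. The total is at most $2e^{-m}$.
\end{proof}

Suppose $Av=0$ and $|\supp v|>0.9n$. By symmetry, at the cost of a factor $2$ we may assume that $\supp v$ contains at least half of $V_0$. With probability at least $1-e^{-cn}$, more than half of the vertices of $V_0$ have regular neighborhoods in both $V_1$ and $V_2$. So some vertex $i\in V_0$ has regular neighborhoods there and $v_i\ne0$.

Fix $i$, let $B$ be the minor without $i$, and let $x$ be the deleted column without its diagonal entry. The column space of $B$ carries the symmetric form $\langle Bu,Bu'\rangle=u^TBu'$. The equation $Av=0$ implies the event $\mathcal E$ that
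\[
x_1,x_2\text{ are regular},\qquad x\text{ is in the column space of }B,\qquad\langle x,x\rangle=0.
\]
Since $n\le e^{2d}$, it suffices to show that $\P(\mathcal E)\le e^{-6d}$.

We decouple as in \cite{CTV}. Let $x_1',x_2'$ be independent copies of $x_1,x_2$. By two applications of Cauchy--Schwarz, $\P(\mathcal E)^4$ is at most the probability that $\mathcal E$ holds for all four choices of $x_1$ or $x_1'$ and $x_2$ or $x_2'$. On that event $z=x_1-x_1'$ and $y=x_2-x_2'$, extended by zeros, lie in the column space of $B$, and $2\langle z,y\rangle=0$. Choose a solution $w$ of $Bw=y$ with minimal support, as a function of $B$ and $y$. Then $z\cdot w=0$. We split into four cases.

Case 1: $|\supp y|<D/4$. Then $x_2'$ shares at least $D/4$ of the at most $2D$ ones of $x_2$. This has probability at most $4^Dp^{D/4}$.

Case 2: $|\supp y|\ge D/4$ and $|\supp w|<40$. Every vertex of $\supp y$ has a neighbor in $\supp w$. For fixed $y$, this has probability at most $n^{40}(40p)^{D/5}$.

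Case 3: $40\le|\supp w|\le0.9(n-1)$. Since $|\supp y|\le4D$, Lemma \ref{sshort} bounds the probability by $2ne^{-31d}+e^{-cn}$.

Case 4: $|\supp w|>0.9(n-1)$. Then $w_1$ has more than $\gamma m$ nonzero entries. By Lemma \ref{structure}, it is structured with probability at most $e^{-cn}$. If it is not, the probability that $x_1$ is regular and $(x_1-x_1')\cdot w_1=0$ is at most $N^{-1/4}$.

For small $p_0$ each of these terms is at most $e^{-25d}$. Thus $\P(\mathcal E)^4\le5e^{-25d}$, as required. \qed

\section{Some results on lattices}

From now on $\ep\le p\le1-\ep$, and the notation of Sections 5--7 is no longer in force. In this section $B$ is the adjacency matrix of $G(n,p)$. Our aim is the following lemma.

\begin{lemma}\label{lattice}
Fix $\alpha,\beta,C_0>0$. With probability at least $1-e^{-cn^2}$, either $B$ is singular or both of the following hold.
\begin{enumerate}
\item[(a)] Every lattice $\Lambda$ with $B\Z^n\subset\Lambda\subset\Z^n$ and $[\Z^n:\Lambda]\ge n^{\beta n}$ contains at most $e^{\alpha n}$ points of $\{0,1\}^n$.
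\item[(b)] If $|\det B|\le n^{0.4n}$, then at most $e^{\alpha n}$ points $x\in\{0,1\}^n$ satisfy $|B^{-1}x|\le n^{C_0}$.
\end{enumerate}
\end{lemma}

We use two published results. The first is the reverse Minkowski theorem \cite[Theorem 1.2]{RS}. It states that a lattice of rank $j$, all of whose sublattices have determinant at least $1$, satisfies $\sum_y\exp(-100\pi(\ln j+2)^2|y|^2)\le3/2$. So if $\Gamma$ has rank at most $n$, and each of its sublattices $\Gamma'$ has determinant at least $\sigma^{\rank\Gamma'}$, then
\begin{equation}\label{RM}
|\{y\in\Gamma:|y|\le R\}|\le2\exp(CR^2\sigma^{-2}\ln^2n).
\end{equation}
The second is \cite[Corollary 2.4]{RV}. For a Bernoulli vector $\xi$, a matrix $P$ with $\|P\|\le1$, and any vector $a$,
\begin{equation}\label{ball}
\P\big(|P\xi-a|\le c\|P\|_{\rm HS}\big)\le2\exp(-c\|P\|_{\rm HS}^2),
\end{equation}
where $c>0$ depends only on $\ep$.

All subspaces of $\R^n$ below are rational. The height of $V$ is $h(V)=\ln\det(V\cap\Z^n)$. Let $\Gamma_V$ be the orthogonal projection of $\Z^n$ to $V^\perp$. We need these standard facts \cite[Chapter I]{Sch}.
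\begin{itemize}
\item $h(V)=h(V^\perp)\ge0$, and only finitely many subspaces have height below a given bound.
\item For $Y\supset V$, the lattice $Y\cap\Gamma_V$ has determinant $e^{h(Y)-h(V)}$.
\item $h(U+V)+h(U\cap V)\le h(U)+h(V)$. In particular, adding or intersecting with a coordinate subspace does not increase height.
\end{itemize}

For $\lambda>0$ put $f_\lambda(Y)=h(Y)+\lambda\dim Y$. This function is submodular, so it has a largest minimizer $\cl_\lambda V$ among the subspaces containing $V$. Submodularity also shows that $\cl_\lambda$ preserves inclusions, and clearly $\cl_\lambda\cl_\lambda V=\cl_\lambda V$. From the definition,
\[
\dim\cl_\lambda V\le\dim V+h(V)/\lambda,
\]
and every sublattice of $\Gamma_{\cl_\lambda V}$ of rank $j$ has determinant at least $e^{-\lambda j}$.

\begin{lemma}\label{cover}
There is a family $\mathcal C$ of $e^{o(n^2)}$ subspaces, each of height $o(n\ln n)$ and dimension at least $\alpha n/2$, with the following property. If $h(V)\le2n\ln\ln n$ and a translate of $V$ contains at least $e^{\alpha n/2}$ points of $\{0,1\}^n$, then $\dim(Y+V)\le\dim V+o(n)$ for some $Y\in\mathcal C$.
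\end{lemma}

\begin{proof}
Take $\lambda=(\ln n)^{0.2}$ and $K=(\ln n)^{0.4}$. Subtract one of the given points from all of them to obtain a set $P\subset V\cap\{0,\pm1\}^n$. Start with $Y=0$. As long as some $x\in P$ allows it, replace $Y$ by a space $\cl_\lambda(Y+\R x)$ that increases $\dim Y+f_\lambda(Y)$ by at least $K$.

Throughout, $Y\subset\cl_\lambda V$. Hence $\dim(Y+V)\le\dim V+o(n)$ and $f_\lambda(Y)\le f_\lambda(\cl_\lambda V)\le2\lambda n$. The process therefore stops within $3\lambda n/K=o(n)$ steps. The final $Y$ is determined by the vectors used, so it has $e^{o(n^2)}$ possible values. These form $\mathcal C$.

It remains to bound $\dim Y$ from below. For $x\in P$ put $Y_x=\cl_\lambda(Y+\R x)$. Since the process has stopped, $Y_x\cap\Gamma_Y$ has rank at most $K$ and determinant at most $e^K$. Its nonzero vectors have length at least $e^{-\lambda}$. By Minkowski's second theorem, its real span is generated by lattice vectors of length at most $e^{O(\lambda K)}=n^{o(1)}$. By \eqref{RM}, there are at most $\exp(n^{o(1)})$ different spaces $Y_x$. Each contains at most $2^{\dim Y+K}$ points of $P$, because $P$ is a translate of a subset of the cube. Thus $\dim Y\ge\alpha n/2$.
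\end{proof}

\begin{lemma}\label{height}
Fix $0<\delta<1/10$. Let $W$ be a fixed subspace of dimension $k\le(1-\delta)n$ with $h(W)\le n\ln n$. With probability at least $1-e^{-cn^2}$, where $c=c(\delta,\ep)$, every subspace $Z\supset BW$ with $\dim Z\le k+\delta^2n$ satisfies
\[
h(Z)\ge(k/2-50\delta n)\ln n.
\]
\end{lemma}

\begin{proof}
Put $\lambda=12\delta^{-1}\ln n$. The space $\{(w,Bw):w\in W\}$ has height at most $2n\ln n$. Adding the first $n$ coordinate vectors shows that $h(BW)\le2n\ln n$. So $Y^*=\cl_{\lambda/3}(BW)$ has codimension at least $\delta n/2$.

Call a set $J$ of $\lceil\delta^2n\rceil$ coordinates \emph{free} for a subspace $Y$ if two conditions hold.
\begin{enumerate}
\item $\sum_{i\in J}\operatorname{dist}(e_i,Y)^2\ge\delta^3n/4$.
\item For each prime $\ell\le e^{2\sqrt n}$, the images of the $e_i$, $i\in J$, span at least $\delta^3n/4$ dimensions in $\Gamma_Y/\ell\Gamma_Y$.
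\end{enumerate}
The sum of $\operatorname{dist}(e_i,Y^*)^2$ over all $i$ is the codimension of $Y^*$. For each $\ell$, some of the $e_i$ form a basis of $\Gamma_{Y^*}/\ell\Gamma_{Y^*}$. By Hoeffding's inequality for sampling without replacement, at least half of all sets $J$ are free for $Y^*$, whatever $B$ is. So, losing a factor $2$, we may fix $J$ and bound the probability that the conclusion fails while $J$ is free for $Y^*$. In that case $J$ is also free for every subspace of $Y^*$.

Relabel so that $J$ comes last. Let $0=W_0\subset W_1\subset\dots\subset W_{k'}$ be the distinct spaces $W\cap\R^{[s]}$ with $s\le n-|J|$. Thus $k'\ge k-|J|$. Choose $w_j$ so that $W_j\cap\Z^n=(W_{j-1}\cap\Z^n)+\Z w_j$. Its last nonzero coordinate has position $s_j$ and value $g_j$, and the $s_j$ increase. The heights $h(W_j)$ are nondecreasing and at most $n\ln n$. So for all but $\sqrt n\ln n$ values of $j$,
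\begin{equation}\label{short}
\operatorname{dist}(w_j,W_{j-1})=e^{h(W_j)-h(W_{j-1})}\le e^{\sqrt n}.
\end{equation}

Expose the columns of $B$ in order. At step $j$, condition on the columns before $s_j$ and on the entries of column $s_j$ outside $J$. Then $Y=\cl_{\lambda/3}(BW_{j-1})\subset Y^*$ is known, and $x=Bw_j=a+g_j\xi$, where $a$ is known and $\xi$ is a Bernoulli vector on $J$. We claim that if \eqref{short} holds and $J$ is free for $Y$, then with conditional probability at least $1-e^{-cn}$,
\begin{equation}\label{step}
x\notin Y\quad\text{and}\quad h(Y+\R x)-h(Y)\ge\tfrac12\ln n-C.
\end{equation}

Use bars for projection to $Y^\perp$. By \eqref{ball}, $|\bar x|\ge c|g_j|\sqrt n$ with probability at least $1-e^{-cn}$. Write $\bar x=\kappa z$, with $z$ primitive in $\Gamma_Y$ and $\kappa$ a positive integer. The height increment in \eqref{step} is $\ln|z|$, so \eqref{step} holds if $\kappa$ divides $g_j$. We have $|z|\ge e^{-\lambda/3}$, and $|\bar x|\le ne^{\sqrt n}$ by \eqref{short}. Hence $\kappa\le e^{2\sqrt n}$. If $\kappa\nmid g_j$, some prime $\ell\le e^{2\sqrt n}$ divides $\kappa$ to a higher power than it divides $g_j$. For given $\ell$ this confines $\bar\xi$ to a single coset of $\ell\Gamma_Y$, which has probability at most $(1-\ep)^{\delta^3n/4}$. A union bound over $\ell$ proves the claim.

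The probability that these exceptional events occur at more than $\delta^2n$ steps is at most $2^ne^{-c\delta^2n^2}$. Otherwise, when $J$ is free for $Y^*$, \eqref{step} holds at $k-3\delta^2n$ or more steps.

Let $\Phi_j$ be the minimum of $f_\lambda(Z)$ over $Z\supset BW_j$. It is nondecreasing in $j$, and $\Phi_0=0$. Suppose \eqref{step} holds at step $j$, and let $Z$ attain $\Phi_j$. Since $Z\cap Y\supset BW_{j-1}$, submodularity gives
\[
\Phi_j\ge\Phi_{j-1}+f_\lambda(Z+Y)-f_\lambda(Y).
\]
If $\dim(Z+Y)=\dim Y+1$, then $Z+Y=Y+\R x$, and the increment is at least $\lambda+\frac12\ln n-C$. If $\dim(Z+Y)\ge\dim Y+2$, the increment is at least $2(\lambda-\lambda/3)\ge\lambda+\ln n$, because $Y$ minimizes $f_{\lambda/3}$. So every $Z$ as in the lemma satisfies
\[
h(Z)\ge(k-3\delta^2n)\big(\lambda+\tfrac12\ln n-C\big)-\lambda(k+\delta^2n)\ge(k/2-50\delta n)\ln n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lattice}]
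Take $\delta$ small in terms of $\alpha,\beta,C_0$. Intersect each $Y\in\mathcal C$ with coordinate hyperplanes to obtain a space $Y'$ of dimension $\lceil\delta n\rceil$ and height $o(n\ln n)$. With probability at least $1-e^{-cn^2}$, the conclusion of Lemma \ref{height} holds for all the spaces $W=Y'^\perp$. Assume this, and let $M=B^{-1}$.

Suppose (a) or (b) fails, with $S$ the offending set of points. In (a), give $\Lambda$ the Euclidean norm. In (b), take $\Lambda=\Z^n$ with the norm $(|x|^2+n^{-2C_0}|Mx|^2)^{1/2}$. In both cases the points of $S$ have norm at most $\sqrt{2n}$. Choose a sublattice $\Lambda_0$ minimizing $\det\Lambda_0/(\ln n)^{2\rank\Lambda_0}$, and let $V$ be its span. Then $\Lambda_0=\Lambda\cap V$ and
\[
e^{h(V)}\le\det\Lambda_0\le(\ln n)^{2n}.
\]
By minimality, \eqref{RM} applies to $\Lambda/\Lambda_0$ with $\sigma=\ln^2n$. So $S$ meets only $e^{o(n)}$ translates of $V$, and Lemma \ref{cover} provides some $Y\in\mathcal C$.

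Put $V'=V\cap Y'$. It has codimension $o(n)$ in $Y'$ and height $o(n\ln n)$. As $B$ is symmetric, $(MV')^\perp=BV'^\perp\supset BY'^\perp$. Lemma \ref{height} gives
\begin{equation}\label{lower}
h(MV')\ge(1/2-51\delta)\,n\ln n.
\end{equation}

Now $M$ maps $V'\cap B\Z^n$ onto $MV'\cap\Z^n$, which lets us bound this height from above.

In (a), the index of $\Lambda\cap V'$ in $\Z^n\cap V'$ is at most that of $\Lambda_0$ in $\Z^n\cap V$, which is $n^{o(n)}$. So $V'\cap B\Z^n$ has determinant at most $n^{o(n)}[\Lambda:B\Z^n]\le|\det B|\,n^{-\beta n+o(n)}$. The squared singular values of $B$ sum to at most $n^2$, so any product of distinctly indexed singular values is at most $(en)^{n/2}$. Hence $M$ multiplies volumes of any dimension by at most $(en)^{n/2}/|\det B|$. We obtain $h(MV')\le(1/2-\beta+o(1))n\ln n$.

In (b), $V'\cap B\Z^n$ has determinant at most $|\det B|\,n^{o(n)}$. If $\sigma_i$ are the singular values of $M$ restricted to $V$, then $\prod_i\max(1,n^{-C_0}\sigma_i)\le\det\Lambda_0=n^{o(n)}$. So $M$ multiplies volume on $V'$ by at most $n^{C_0\delta n+o(n)}$. We obtain $h(MV')\le(0.4+C_0\delta+o(1))n\ln n$.

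For small $\delta$, both bounds contradict \eqref{lower}.
\end{proof}

\section{Proof of Lemma \ref{dlong}}

Let $\alpha>0$ be small. We write $\alpha'$ for any quantity that tends to $0$ with $\alpha$. Call a vertex \emph{typical} if its degree is within $\alpha n$ of $pn$. By \eqref{corank} and Chernoff's inequality, there is a constant $k_0=k_0(\alpha)$ such that, outside an event of probability $10^{-n}$, we have $\corank A\le\alpha n$ and at most $k_0$ vertices are atypical. Assume this, together with the event in the lemma.

Let $R$ index a row basis of $A$, and put $\nu=|R|\ge(1-\alpha)n$. There is a non-isolated vertex $j\notin R$. The principal submatrix $A'$ on $R\cup\{j\}$ has corank one. Its primitive integer kernel vector $v$, extended by zeros, lies in $\ker A$ and is supported on non-isolated vertices. By the hypothesis on circuits, $v$ has more than $\gamma n$ nonzero entries modulo every prime.

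The adjugate of $A'$ is $\pm tvv^T$ for a positive integer $t$. If $v_i\ne0$, let $B$ be $A'$ with the vertex $i$ removed, let $x\in\{0,1\}^\nu$ be the removed column, and put $M=B^{-1}$ and $\Delta=|\det B|$. Then
\[
\Delta=tv_i^2,\qquad Mx=-(v_k)_{k\ne i}/v_i,\qquad x^TMx=0.
\]
The order $\operatorname{ord}(x)$ of $x$ in $\Z^\nu/B\Z^\nu$ is $|v_i|$. Put $\beta=\gamma/200$, where we may assume $\gamma\le1$, and put $C_0=k_0+3$.

\begin{lemma}\label{choice}
There is a typical vertex $i$ with $v_i\ne0$ for which one of the following holds.
\begin{enumerate}
\item[(1)] The largest divisor of $\Delta$ coprime to $\operatorname{ord}(x)$ is at least $\nu^{\beta\nu}$.
\item[(2)] $\operatorname{ord}(x)\ge\nu^{\beta\nu}(2\Delta)^{1/3}$.
\item[(3)] $\Delta\le\nu^{0.4\nu}$ and $|Mx|\le\nu^{C_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $t\ge\nu^{0.01\nu}$. For each prime $\ell$, at least $\gamma n/2$ typical vertices have $\ell\nmid v_i$. Averaging over $i$, we find a typical vertex for which the part of $t$ coprime to $v_i$ is at least $t^{\gamma/2}$. This gives (1).

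Otherwise choose the typical vertex with $|v_i|$ largest. The columns of the atypical vertices in $\supp v$ are independent, since there are no short circuits. Their Gram determinant is at least $1$, so their least singular value is at least $n^{-k_0}$. Thus $Av=0$ gives $|v|\le\nu^{C_0}|v_i|$. If (3) fails, then $|v_i|\ge\nu^{0.195\nu}$. In that case $\operatorname{ord}(x)/(2\Delta)^{1/3}=(|v_i|/2t)^{1/3}\ge\nu^{0.06\nu}$, which gives (2).
\end{proof}

\begin{lemma}\label{count}
Let $B$ be invertible and satisfy the conclusions of Lemma \ref{lattice} in dimension $\nu$, with parameters $\alpha$, $\alpha\beta$, $C_0$. Let $\mathcal X$ be the set of $x\in\{0,1\}^\nu$ with $x^TMx=0$. Then at most $e^{\alpha'n}$ elements of $\mathcal X$ satisfy one of {\rm(1)--(3)}.
\end{lemma}

\begin{proof}
Condition (3) is handled by Lemma \ref{lattice}(b). For the others, fix a prime $\ell\mid\Delta$. Let $o_\ell(y)$ be the $\ell$-part of $\operatorname{ord}(y)$, let $|\cdot|_\ell$ be the $\ell$-adic absolute value, and put $\theta=|2\Delta|_\ell^{-1/3}$. We define three lattices between $B\Z^\nu$ and $\Z^\nu$, each of index a power of $\ell$.

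The first is $\Lambda_0=\{y:o_\ell(y)=1\}$, whose index is the $\ell$-part of $\Delta$. For the other two put
\[
\Lambda_a=\{y\in\Z^\nu:|y^TMx_a|_\ell\le\theta\},\qquad a=1,2.
\]
Here $x_1$ maximizes $o_\ell$ on $\mathcal X$, and $x_2$ maximizes it on $\mathcal X\setminus\Lambda_1$. If the latter set is empty, take $x_2=x_1$. The values $y^TMx_a$ modulo $\Z$ form a cyclic group of order $\operatorname{ord}(x_a)$. So $\Lambda_a$ has index at least $o_\ell(x_a)/\theta$.

For $x\in\mathcal X$, the Gram matrix of $x_1,x_2,x$ with respect to $M$ has zero diagonal. Its determinant is therefore
\[
2\,(x_1^TMx_2)(x_1^TMx)(x_2^TMx).
\]
By Jacobi's identity, all minors of $M$ lie in $\Delta^{-1}\Z$. By Cauchy--Binet, so does this determinant. Thus the product of the three pairings has $\ell$-adic absolute value at most $\theta^3$. If $x\notin\Lambda_1$, the first two pairings both exceed $\theta$ in absolute value, and so $x\in\Lambda_2$. Hence every $x\in\mathcal X$ lies in one of $\Lambda_1,\Lambda_2$ whose index is at least $o_\ell(x)/\theta$.

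Let $g_\ell(x)$ be the largest index of one of the three lattices containing $x$. Either of (1) and (2) implies $\prod_{\ell\mid\Delta}g_\ell(x)\ge\nu^{\beta\nu}$. Since $\Delta\le\nu^{\nu/2}<\nu!$, fewer than $\nu$ primes divide $\Delta$. Keep the $\lceil\alpha\nu\rceil$ primes with the largest $g_\ell(x)$, or all of them if there are fewer, and intersect the corresponding lattices. The result contains $x$ and has index at least $\nu^{\alpha\beta\nu}$. There are at most $\sum_{s\le\lceil\alpha\nu\rceil}\binom\nu s3^s\le e^{\alpha'n}$ such intersections. By Lemma \ref{lattice}(a), each contains at most $e^{\alpha\nu}$ points of the cube.
\end{proof}

There are at most $e^{\alpha'n}$ choices for $R\cup\{j\}$ and $i$. Fix one. Then $B$ is the adjacency matrix of $G(\nu,p)$, and $x$ is an independent Bernoulli vector. Except with probability $e^{-cn^2}$, Lemma \ref{count} confines $x$ to a set of size $e^{\alpha'n}$ that depends only on $B$. As $i$ is typical, $x$ has $(p+O(\alpha))n$ ones. Each such vector has probability at most $(p^pq^q)^ne^{\alpha'n}$. The total probability is therefore at most
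\[
(p^pq^q)^ne^{\alpha'n}+2\cdot10^{-n}.
\]
Taking $\alpha$ small completes the proof. \qed

\section{Open problems}

The natural statement that Theorem \ref{main} falls short of is that part (i) holds at $p=1/2$ as well.

\begin{question}
Is $G(n,1/2)$ singular with probability $(1+o(1))\binom n22^{1-n}$?
\end{question}

Our proof of Lemma \ref{dlong} charges for the entropy of one column. At $p=1/2$ this matches the exponential cost of a pair of twins, so nothing is left to absorb the factor $e^{\alpha'n}$. One would need to show that a typical minor $B$ admits far fewer singular extensions than Lemma \ref{count} allows. Without symmetry, the corresponding asymptotic for sign matrices is the result of \cite{HSW}.

Below $\ln n/(2n)$ twins become common, and the appropriate benchmark for the rank is the Karp--Sipser bound of \cite{DGM,GKSS}. It would be interesting to find the asymptotic probability that this bound is not attained when $np\to\infty$. We have also not treated the case $p\to1$.

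\end{document}
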